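\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}
\def\C{\mathbb{C}}\def\P{\mathbb{P}}\def\F{\mathbb{F}}\def\T{\mathbb{T}}
\DeclareMathOperator{\Bohr}{Bohr}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Almost-periods of optimal rank]{Bohr sets of optimal rank among the almost-periods of convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Croot and Sisask showed that if $A$ has density $\alpha$ in a finite group then, for $p\geq2$, the $L^p$-almost-periods of $\mu_A*f$ with error $\epsilon$ have density at least $e^{-O(d)}$, where $d=p\epsilon^{-2}\log(e/\alpha)$. We show that in a cyclic group they contain a Bohr set of rank $O(d)$, and in an abelian group of bounded exponent a subgroup of index $e^{O(d)}$. One Bohr set or subgroup serves all functions $f$, the results extend to $1<p<2$, and the bounds have the right order in all three parameters. In an arbitrary finite abelian group we lose one logarithm in the rank.
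\end{abstract}

\maketitle
\tableofcontents
\parindent 0mm
\parskip 3mm

\section{Introduction and statements of results}

Averaging a function over the translates of a large set makes it nearly invariant under many translations. Croot and Sisask \cite{CS} made this precise by random sampling. In the form given to it by Sanders \cite{San}, the global version of their theorem reads as follows. If $A$ has density $\alpha$ in a finite group, $\mu_A:=1_A/|A|$ and $p\geq2$, then for each function $f$ the elements $t$ satisfying
\begin{equation}\label{ap}
\norm{\mu_A*f(x+t)-\mu_A*f(x)}_p\leq\epsilon\norm{f}_p
\end{equation}
have density at least $(\alpha/2)^{Cp/\epsilon^2}$. Most applications need these almost-periods to contain a Bohr set or a subgroup, and the usual ways of finding one weaken the bound. Our aim is to show that, in the two principal abelian settings, the rank can be as small as the exponent in the theorem of Croot and Sisask.

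\subsection{Notation}
Throughout, $G$ is a finite abelian group. Convolutions and norms use counting measure, and $\tau_tf(x):=f(x+t)$. We write $\norm{\sigma}_{p\to p}$ for the norm of $f\mapsto\sigma*f$ on $L^p(G)$. By duality this is unchanged when $p$ is replaced by $p':=p/(p-1)$, and we put $p^*:=\max(p,p')$. Characters take values in $\T:=\R/\Z$, where $\norm{\cdot}$ is the distance to $0$. The \emph{Bohr set}
\[ \Bohr(\Gamma,\rho):=\{t\in G:\norm{\gamma(t)}\leq\rho\text{ for all }\gamma\in\Gamma\} \]
has \emph{rank} $|\Gamma|$ and \emph{radius} $\rho$; for $\rho\leq1$ its density is at least $\rho^{|\Gamma|}$. Logarithms are natural. The positive constants $c,C$ are absolute, except in \S\ref{torsion} and the appendix, where they may depend on the exponent of $G$.

\subsection{The almost-periodicity results}
We begin with dense sets.

\begin{theorem}[$L^p$-almost-periodicity, Bohr set version]\label{main}
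Let $A\subseteq G$ have density $\alpha>0$, let $k\geq1$ be a parameter, and put $d:=k\log(e/\alpha)$. There is a Bohr set $T$ of radius at least $(2d)^{-C}$ and density at least $(2d)^{-Cd}$ such that
\begin{equation}\label{concl}
\norm{\mu_A*f(x+t)-\mu_A*f(x)}_p\leq20\sqrt{p^*/k}\,\norm{f}_p
\end{equation}
for all $t\in T$, all $1<p<\infty$ and all $f:G\to\C$. If $G$ is cyclic, or more generally is generated by at most $d$ elements, then $T$ has rank at most $Cd$. In general it has rank at most $Cd\log2d$.
\end{theorem}

Taking $k=400p^*/\epsilon^2$ gives \eqref{ap}. The logarithm can also be removed at the other extreme, when $G$ has bounded exponent. There small doubling can replace density.

\begin{theorem}[$L^p$-almost-periodicity, subgroup version]\label{subgroup}
Suppose that $mG=0$, let $A\subseteq G$ be a non-empty set with $|A+A|\leq K|A|$, and let $k\geq1$. There is a subgroup $V$ of size
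\[ |V|\geq(2K)^{-C_mk}|A| \]
such that \eqref{concl} holds for all $t\in V$, all $1<p<\infty$ and all $f:G\to\C$.
\end{theorem}

Neither the rank $Cd$ nor the exponent $C_mk$ can be improved beyond the constant, even if one asks about a single function.

\begin{proposition}[Sharpness]\label{sharp}
Let $1<p<\infty$, $0<\epsilon<c$ and $L\geq1$, and put $r:=cp^*\epsilon^{-2}L$.
\begin{enumerate}
\item There are a set $A$ of density at least $e^{-CL}$ in some $\F_2^n$ and a function $f$ such that the solutions of \eqref{ap} have density at most $e^{-r}$.
\item For each $\rho>0$ there are a set $A$ of density at least $e^{-CL}$ in some cyclic group and a function $f$ such that every Bohr set of radius $\rho$ consisting of solutions of \eqref{ap} has rank at least $r$.
\end{enumerate}
\end{proposition}

Let us compare this with earlier work. Sanders \cite{San}, Croot, \L aba and Sisask \cite{CLS} and Schoen and Sisask \cite{SS} pass to a Bohr set by adding the set of almost-periods to itself many times and applying Chang's lemma \cite{Ch}. For general $f$ and $p\geq2$ this gives rank $O(p\epsilon^{-2}\log(2/\alpha)\log^2(2/\epsilon\alpha))$. Fei \cite{Fei} recently saved one logarithm in that argument by a martingale estimate, and showed that the Bohr set can be chosen independently of $f$. For $p=2$, Chang's lemma by itself gives rank $O(\epsilon^{-2}\log(2/\alpha))$, so our theorems may also be read as its extension to $L^p$.

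\subsection{An application}
Values of $p$ close to $1$ give almost-periodicity in total variation.

\begin{corollary}\label{L1}
Let $A$ have density $\alpha$ in a cyclic group, and let $\beta,\epsilon\in(0,1]$. There is a Bohr set $T$ of rank at most $r:=C\epsilon^{-2}\log(e/\alpha)\log(e/\beta)$ and radius at least $r^{-C}$ such that
\[ \norm{\mu_A*\mu_B(x+t)-\mu_A*\mu_B(x)}_1\leq\epsilon \]
for every $t\in T$ and every set $B$ of density at least $\beta$. In particular $2A-2A$ contains a Bohr set of rank $O(\log^2(e/\alpha))$ and radius at least $(2\log(e/\alpha))^{-C}$.
\end{corollary}

Indeed, choose $p\leq2$ with $p^*=2\log(e/\beta)$ and apply \eqref{concl} to $f=\mu_B$, using $\norm{g}_1\leq|G|^{1/p^*}\norm{g}_p$. With $B=A$ and $\epsilon=1$, the sets $2A$ and $2A-t$ must meet. Fei \cite{Fei} and Hosseini, Kelley and Lovett \cite{HKL} obtained such statements, in all finite abelian groups, with the cube of the logarithm in place of the square.

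The paper is organized as follows. After recalling some facts about entropy in \S\ref{prelims}, we describe our smoothing procedure in \S\ref{smoothing} and deduce Theorem \ref{main} in \S\ref{bohr}. Theorem \ref{subgroup} is proved in \S\ref{torsion}, using a mixing estimate whose proof occupies the appendix. The examples are in \S\ref{examples}, and \S\ref{remarks} records what remains open.

\section{Preliminaries on entropy}\label{prelims}
Our random variables take finitely many values, and $H$ and $I$ denote entropy and mutual information. If $X$ takes values in $G$ and $W$ is arbitrary, we write
\[ D(X\mid W):=\log|G|-H(X\mid W)\geq0. \]
Let $V$ be a subgroup, either fixed or determined by $W$, with quotient map $\pi_V$. Then $D=E_V+D_V$, where
\begin{align*}
E_V(X\mid W)&:=\E\log[G:V]-H(\pi_VX\mid W),\\
D_V(X\mid W)&:=\E\log|V|-H(X\mid W,\pi_VX).
\end{align*}
Both are non-negative, and further conditioning can only increase them. For an $r$-tuple of variables we use $G^r$ and $V^r$, so that the chain rule reads $D(X,Y)=D(X)+D(Y\mid X)$. We apply the same notation to probability measures; thus $D(\mu_A)=\log(1/\alpha)$.

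We shall use Gibbs' inequality: for $h\geq0$,
\begin{equation}\label{gibbs}
\E\log h(X)\leq D(X)+\log\E_{x\in G}h(x).
\end{equation}
We also use that the relative entropy of $\mu$ with respect to $\nu$ is at least $\norm{\sqrt\mu-\sqrt\nu}_2^2$ and does not increase under maps. Finally, martingale differences $\xi_i$ satisfy
\begin{equation}\label{mart}
\Big(\E\Big|\sum\xi_i\Big|^p\Big)^{2/p}\leq(p-1)\sum(\E|\xi_i|^p)^{2/p}\qquad(p\geq2);
\end{equation}
see for instance \cite{RX}.

\section{Smoothing by resampling}\label{smoothing}
Sampling $j$ points gives almost-periods with error about $j^{-1/2}$, and each further point lowers their density. The idea of the proof is that this loss can be put to use. If the $(j+1)$st point is expensive, then averaging over the almost-periods found with $j$ points raises the entropy of the measure by the same amount. Since the entropy is bounded, we soon reach a measure for which all further points are cheap.

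Fix a probability measure $\mu$ and a subgroup $V$; for Theorem \ref{main} only $V=G$ is needed. Let $X_0,X_1,\dots$ be independent with law $\mu$, and put
\[ W_j:=(\pi_VX_1,X_2-X_1,\dots,X_j-X_1),\qquad F(j):=D_V(X_1\mid W_j). \]
Thus $F(1)=D_V(\mu)$. Let $X_1'$ be a conditionally independent copy of $X_1$ given $W_j$, and put $t:=X_1'-X_1$. We call the law of $t$ the \emph{$j$-point resampling measure} of $\mu$ relative to $V$. It is symmetric, and $(X_1+t,\dots,X_j+t)$ has the same law as $(X_1,\dots,X_j)$. For $V=G$ this is Fei's version \cite{Fei} of the construction in \cite{CS}.

\begin{lemma}\label{entropy}
If tildes denote an independent copy of the variables, then
\begin{equation}\label{split}
F(i)+F(j)-F(i+j)=D_V(\tilde X_1-X_1\mid\tilde W_i,W_j).
\end{equation}
Moreover the $j$-point resampling measure $\nu$ satisfies
\begin{equation}\label{drop}
D_V(\mu*\nu)\leq D_V(X_0-X_1\mid W_j)=F(1)+F(j)-F(j+1).
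\end{equation}
\end{lemma}
\begin{proof}
By independence, $F(i)+F(j)=D_V(\tilde X_1,X_1\mid\tilde W_i,W_j)$. Apply the chain rule, revealing $\tilde X_1-X_1$ first. All differences between the $i+j$ points are then known, so what remains is $F(i+j)$. This proves \eqref{split}, and its case $i=1$ is the equality in \eqref{drop}. For the inequality, write $X_0+t=(X_0-X_1)+X_1'$ and condition on $W_j$ and $X_1'$.
\end{proof}

Next we show that the errors from successive averagings add in square. The proof adapts Fei's martingale argument \cite{Fei} to a measure that changes at every step. The pairing of a forward with a backward martingale goes back to Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{error}
Let $\mu_0=\mu$ and $\mu_{i+1}=\mu_i*\nu_i$ for $0\leq i<n$, where $\nu_i$ is the $j_i$-point resampling measure of $\mu_i$ relative to some subgroup. Put $N:=\nu_0*\dots*\nu_{n-1}$. Then, for $1<p<\infty$,
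\[ \norm{\mu_n*N-\mu}_{p\to p}\leq8\Big(p^*\sum_{i<n}1/j_i\Big)^{1/2}. \]
\end{lemma}
\begin{proof}
By duality we may assume that $p\geq2$. Let $\E_{x\in G}|f(x)|^p=1$, and put $f_i:=f+\nu_i*f$ and $g_i:=\mu_i*f_i$. Independently for each $i$, choose points $a_{i1},\dots,a_{ij_i}$ and a shift $t_i$ as in the definition of $\nu_i$. Thus the $a_{il}$ are independent with law $\mu_i$, and so are the $a'_{il}:=a_{il}+t_i$. Let $x_0$ be uniform on $G$ and independent of these, and put $x_{i+1}:=x_i+t_i$. Define
\[ \xi_{il}:=\frac{f_i(x_i-a_{il})-g_i(x_i)}{j_i},\qquad
\xi'_{il}:=\frac{f_i(x_{i+1}-a'_{il})-g_i(x_{i+1})}{j_i}. \]
The $\xi_{il}$ are martingale differences if we reveal $x_0$ and then, for increasing $i$, the points $a_{il}$ followed by $t_i$. Since $x_n$ is also independent of all the points and shifts, the $\xi'_{il}$ are martingale differences if we reveal $x_n$ and then, for decreasing $i$, the points $a'_{il}$ followed by $t_i$. Each of these differences has $p$th moment at most $(4/j_i)^p$. As $x_i-a_{il}=x_{i+1}-a'_{il}$, we have
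\[ \sum_{i,l}(\xi_{il}-\xi'_{il})=\sum_i\big(g_i(x_{i+1})-g_i(x_i)\big), \]
and by \eqref{mart} this has $L^p(\P)$-norm at most $8(p\sum1/j_i)^{1/2}$. The same holds for its conditional expectation given $x_0$. Writing $N_i:=\nu_0*\dots*\nu_{i-1}$, that expectation is the value at $x_0$ of
\[ \sum_iN_i*(\nu_i-\delta_0)*g_i=\sum_i(N_{i+1}*N_{i+1}-N_i*N_i)*\mu*f, \]
which telescopes to $(\mu_n*N-\mu)*f$.
\end{proof}

The two lemmas combine to give a measure with polynomially many almost-periods at a prescribed fine scale.

\begin{proposition}\label{smooth}
Suppose that $D(\mu)\leq L$, where $L>0$. Let $k\geq1$, put $d:=kL$, and let $J$ be a positive integer. There are probability measures $\lambda$, $N$ and $\nu$, the last symmetric, such that
\begin{gather}
\norm{\lambda*N-\mu}_{p\to p}\leq8\sqrt{p^*/k}\qquad(1<p<\infty),\label{s1}\\
D(\nu)\leq d(2+\log J),\qquad\E_{t\sim\nu}\norm{\tau_t\sqrt\lambda-\sqrt\lambda}_2^2\leq4d/J.\label{s2}
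\end{gather}
\end{proposition}
\begin{proof}
Take $V=G$. As long as the current measure has $F(j+1)-F(j)>d/j$ for some $j\leq J$, convolve it with its $j$-point resampling measure. By \eqref{drop} this lowers $D$ by more than $d/j$. The process therefore stops, at a measure $\lambda$, and the values $j_i$ used satisfy $\sum1/j_i\leq L/d=1/k$. Lemma \ref{error} gives \eqref{s1}.

Now let $F$ refer to $\lambda$, and let $\nu$ be its $J$-point resampling measure. Conditioning on $W_J$ and $X_1'$ gives
\[ D(\nu)\leq F(J)\leq L+\sum_{j<J}d/j\leq d(2+\log J). \]
Also $I(X_1;X_0-X_1\mid W_J)=F(J+1)-F(J)\leq d/J$ by \eqref{drop}. The left side is the expected relative entropy of $\tau_{X_1}\lambda$ with respect to $\bar\lambda:=\E(\tau_{X_1}\lambda\mid W_J)$. Hence $\E\norm{\tau_{X_1}\sqrt\lambda-\bar\lambda^{1/2}}_2^2\leq d/J$. The same is true with $X_1'$ in place of $X_1$, and the triangle inequality finishes the proof.
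\end{proof}

\section{Obtaining Bohr sets of translates}\label{bohr}
Chang's lemma, applied to the measure $\nu$ above, produces a Bohr set of rank about $d\log J$. That set is as dense as a Bohr set of rank $O(d)$, and the next lemma shows that it contains one, provided $G$ has little torsion.

\begin{lemma}[Rank reduction]\label{rank}
Let $r\geq1$ and $Q\geq C$ be integers, and suppose that $G$ is generated by at most $r$ elements. If $|\Gamma|\leq Q$ and $\Bohr(\Gamma,Q^{-20})$ has density at least $Q^{-r}$, then there is a set $\Lambda$ of at most $6r+5$ characters with
\[ \Bohr(\Lambda,Q^{-2})\subseteq\Bohr(\Gamma,Q^{-8}). \]
\end{lemma}
\begin{proof}
Write $B(\rho):=\Bohr(\Gamma,\rho)$ and $\theta(t):=(\gamma(t))_{\gamma\in\Gamma}$, and give $\T^\Gamma$ the supremum norm. The characters in $\Lambda$ will be random integer combinations $t\mapsto n\cdot\theta(t)$, chosen in two rounds.

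The first round forces $\theta(t)$ to be near a torsion point. Let $\mathcal N\subseteq G$ be a maximal set whose points have images more than $2Q^{-20}$ apart. Then $|\mathcal N|\leq Q^r$. Call $t'\in\mathcal N$ \emph{minor} if $\norm{q\theta(t')}>Q^{-9}$ for all $1\leq q\leq Q$. If $t'$ is minor and $n$ is uniform on $\{1,\dots,Q^{10}\}^\Gamma$, then $|\E e^{2\pi iqn\cdot\theta(t')}|\leq1/Q$ for these $q$. The Erd\H os--Tur\'an inequality gives
\[ \P(\norm{n\cdot\theta(t')}\leq1/Q)\leq CQ^{-1}\log Q\leq Q^{-1/2}. \]
By the union bound we may choose $2r+1$ such vectors so that each minor $t'$ has $\norm{n\cdot\theta(t')}>1/Q$ for one of them. Suppose that $\norm{n\cdot\theta(t)}\leq Q^{-2}$ for all the chosen $n$. Then the nearest point of $\mathcal N$ to $t$ is not minor, and so $\theta(t)$ lies within $Q^{-8}$ of a point $a$ of order at most $Q$.

The second round forces $a=0$. For $2\leq q\leq Q$, let $P_q$ be the set of points of order exactly $q$ that lie within $Q^{-8}$ of $\theta(G)$, and choose a witness $t_a\in G$ for each $a\in P_q$. For $Q^{-6}\leq\rho\leq Q^{-1}$ the sets $t_a+B(\rho/2q)$ are disjoint, and multiplication by $q$ maps them into $B(\rho)$. This map is at most $q^r$-to-one, whence
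\[ |P_q|\,|B(\rho/2q)|\leq q^r|B(\rho)|. \]
Starting at $\rho=Q^{-1}$, we may apply this $j$ times for some $j>5\log Q/\log2q$, the final radius being at least $Q^{-8}$. Thus $(|P_q|/q^r)^j\leq Q^r$, and so $|P_q|\leq q^{2r}$.

Now let $n$ be uniform on $\{1,\dots,Q^3\}^\Gamma$. Modulo $q$ it is within $1/Q$ of uniform in total variation, so for $a\in P_q$ we have $\P(n\cdot a=0)\leq1/q+1/Q\leq q^{-1/2}$. Since $\sum_{q\geq2}q^{-2}<1$, we may choose $4r+4$ such vectors so that no point of any $P_q$ is annihilated by all of them.

Let $\Lambda$ consist of the characters from both rounds. If $t\in\Bohr(\Lambda,Q^{-2})$ and $a$ is as above, then each $n$ from the second round has $\norm{n\cdot a}\leq Q^{-2}+Q^{-4}<1/Q$, and hence $n\cdot a=0$. Therefore $a=0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $Q:=\lceil Cd^2\rceil$ with $C$ large, and apply Proposition \ref{smooth} to $\mu_A$ with $L=\log(e/\alpha)$ and $J=Q^{60}$. Then $D(\nu)\leq62d\log Q$. As in \cite[Lemma 9]{HKL}, we examine the Fourier transform of a square root. Let $w(\gamma):=|\widehat{\sqrt\lambda}(\gamma)|^2/|G|$, so that $\sum w(\gamma)=1$, and let
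\[ S:=\{\gamma:\hat\nu(\gamma)\geq1-Q^{-50}\}. \]
By Parseval's identity and \eqref{s2} we have $\sum w(\gamma)(1-\hat\nu(\gamma))\leq2d/J$. Hence the weight outside $S$ is at most $2dQ^{-10}$.

Let $\Gamma\subseteq S$ be maximal subject to having no non-trivial relation with coefficients in $\{0,\pm1\}$. Every element of $S$ is a $\{0,\pm1\}$-combination of $\Gamma$. The Riesz product $\prod_{\gamma\in\Gamma}(1+\frac12\cos2\pi\gamma(x))$ has average $1$, and $\log(1+y/2)\geq\log\frac32-(1-y)$ on $[-1,1]$. So \eqref{gibbs} gives
\[ |\Gamma|\leq3D(\nu)\leq186d\log Q\leq Q. \]
Since $1-\cos2\pi y\geq8\norm{y}^2$, Markov's inequality shows that $\nu$ gives mass at least $1/2$ to $\Bohr(\Gamma,Q^{-20})$. If this set has density $\beta$ then $D(\nu)\geq\frac12\log(1/\beta)-\log2$, and thus $\beta\geq Q^{-126d}$.

For $t\in\Bohr(\Gamma,Q^{-8})$, Parseval's identity gives
\[ \norm{\tau_t\sqrt\lambda-\sqrt\lambda}_2^2\leq(2\pi Q^{-7})^2+8dQ^{-10}\leq Q^{-8}. \]
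By the Cauchy--Schwarz inequality, $\norm{\tau_t\lambda-\lambda}_1\leq2Q^{-4}\leq k^{-1/2}$. Young's inequality and \eqref{s1} now yield
\[ \norm{\tau_t\mu_A-\mu_A}_{p\to p}\leq16\sqrt{p^*/k}+k^{-1/2}. \]
In general we take $T=\Bohr(\Gamma,Q^{-8})$. If $G$ has at most $d$ generators, we take instead the Bohr set supplied by Lemma \ref{rank} with $r=\lceil126d\rceil$.
\end{proof}

\section{Groups of bounded exponent}\label{torsion}
In this section $mG=0$. Lemma \ref{rank} is no longer available, and we show instead that one resampling step removes most of $D_V(\mu)$, once $V$ is suitably chosen. Say that $X$ is \emph{$\lambda$-spread given $W$} if $E_V(X\mid W)\leq\lambda\log[G:V]$ for every fixed subgroup $V$. We need the following mixing estimate, which the appendix derives from the polynomial Freiman--Ruzsa theorem.

\begin{proposition}\label{mixing}
Let $(X,U)$ and $(Y,W)$ be independent, and suppose that $Y$ is $\lambda$-spread given $W$, where $0<\lambda<1$. Then
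\[ D(X+Y\mid U,W)\leq\omega(\lambda)\big(D(X\mid U)+D(Y\mid W)\big), \]
where $\omega(\lambda):=C\exp(-c\sqrt{\log(1/\lambda)})$.
\end{proposition}

All that matters is that $\omega$ is summable along geometric progressions.

\begin{lemma}\label{contract}
Let $V_0$ be a subgroup with $D_{V_0}(\mu)\leq L$, and let $k$ be a power of $2$. There is a subgroup $V\subseteq V_0$ with $\log[V_0:V]\leq CkL$ such that the $k$-point resampling measure $\nu$ of $\mu$ relative to $V$ satisfies $D_V(\mu*\nu)\leq L/8$.
\end{lemma}
\begin{proof}
Write $F_V$ for the function $F$ of \S\ref{smoothing}. Let $j$ range over $1,2,4,\dots,k$, and put $\lambda_j:=c\sqrt{j/k}$, with $c$ so small that $\sum_j\omega(\lambda_j)\leq1/16$. Choose $V\subseteq V_0$ to minimize
\[ \log[V_0:V]+\sum_jF_V(j)/\lambda_j. \]
By \eqref{split} we have $F_{V_0}(j)\leq jL$, so comparison with $V_0$ gives $\log[V_0:V]\leq CkL$. For $V'\subseteq V$ we have
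\[ F_V(j)-F_{V'}(j)=\log[V:V']-H(\pi_{V'}X_1\mid W_j)\geq0, \]
where $W_j$ is defined using $V$. By minimality this is at most $\lambda_j\log[V:V']$. Thus $X_1$, translated from its coset into $V$, is $\lambda_j$-spread in $V$ given $W_j$.

Proposition \ref{mixing} in the group $V$, together with \eqref{split}, gives $F_V(2j)\geq2(1-\omega(\lambda_j))F_V(j)$. Hence $F_V(2k)\geq\frac{15}{16}\cdot2kF_V(1)$. The quantity $O(i):=D_V(X_0-X_1\mid W_i)$ is non-negative and non-decreasing in $i$, and so by \eqref{drop}
\[ kD_V(\mu*\nu)\leq kO(k)\leq\sum_{i<2k}O(i)=2kF_V(1)-F_V(2k)\leq kL/8.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{subgroup}]
We may assume that $k$ is a power of $2$. By \cite[Theorem 1.1]{GGMT2}, $A$ is covered by $(2K)^C$ cosets of a subgroup $V_0$ with $|V_0|\leq|A|$. It follows that $|V_0|\geq(2K)^{-C}|A|$ and $D_{V_0}(\mu_A)\leq L:=C\log2K$.

Apply Lemma \ref{contract} repeatedly, with $4^ik$ points at step $i=0,1,\dots$. We obtain decreasing subgroups $V_n$ and measures $\mu_n$ with
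\[ D_{V_n}(\mu_n)\leq8^{-n}L,\qquad\log[V_0:V_n]\leq\sum_iC4^ik\,8^{-i}L\leq2CkL. \]
The subgroups stabilize at some $V$. Convolution does not increase $D_V$, so any limit point $\sigma$ of the measures $\mu_n*N$ of Lemma \ref{error} has $D_V(\sigma)=0$; that is, $\sigma$ is $V$-invariant. That lemma gives $\norm{\sigma-\mu_A}_{p\to p}\leq8\sqrt{4p^*/3k}$, and \eqref{concl} follows.
\end{proof}

\section{Lower bounds}\label{examples}
Our examples are niveau sets in the sense of Ruzsa \cite{Ruz}. In this section norms and convolutions use Haar probability measure.

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $p\geq2$; we treat $p$ and $p'$ together. Put $n:=\lfloor pL/(C_1\epsilon)^2\rfloor$ with $C_1$ large, so that $u:=\sqrt{pL/n}$ is small and comparable to $C_1\epsilon$. We work at first in $\T^n$ or in its subgroup $\{0,\frac12\}^n\cong\F_2^n$. Write $\chi(y):=\cos2\pi y$ and $S(x):=\sum_i\chi(x_i)$, and set
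\[ A:=\{S\geq\sqrt{Ln}\},\qquad f:=e^{iS/\sqrt n},\qquad\phi(x):=\prod_i\big(1+\sqrt{p/n}\,\chi(x_i)\big). \]
Kolmogorov's lower bound for the tails of bounded independent sums shows that $A$ has measure at least $e^{-CL}$. We have $\norm{f}_p=1$, and $\norm{\phi}_{p'}\leq C$ by Taylor expansion in each coordinate. A computation in each coordinate also gives
\[ \phi*f(x)=b\prod_i\big(1+i\vartheta\chi(x_i)\big)=b\big(1+i\vartheta S(x)+O(\vartheta^2(S(x)^2+n))\big), \]
where $b\asymp1$ and $\vartheta\asymp\sqrt p/n$. By symmetry $\E_{a\in A}S(t-a)=\varrho S(t)$, where $\varrho\geq\sqrt{L/n}$. By Hoeffding's inequality and the size of $A$ we have $\E_{a\in A}S(t-a)^2\leq CLn$. So if $S(t)\leq n/2$ then
\[ |\mu_A*\phi*f(t)-\mu_A*\phi*f(0)|\geq cu-Cu^2\geq2\epsilon\norm{f}_p\norm{\phi}_{p'}. \]
By H\"older's inequality, \eqref{ap} then fails for $f$ in $L^p$ and for $\phi$ in $L^{p'}$. In $\F_2^n$ the set $\{S>n/2\}$ has density at most $e^{-n/8}$, which proves (1).

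For (2), restrict $A$, $f$ and $\phi$ from $\T^n$ to the cyclic group $\prod_i\frac1{q_i}\Z/\Z$, where the $q_i$ are distinct large primes. The Riemann sums converge uniformly in $t$, so every almost-period still has $S(t)>n/2$. Suppose that $\Bohr(\Gamma,\rho)$ consists of almost-periods, and let $t\in\Bohr(\Gamma,\rho/J)$. Then the average of $S(jt)$ over $1\leq j\leq J$ exceeds $n/2$. A coordinate with $\norm{t_i}>2/J$ contributes at most $1/4$ to this average, so at least $n/3$ coordinates have $\norm{t_i}\leq2/J$. If all $q_i\geq J$, comparing densities gives $(\rho/J)^{|\Gamma|}\leq2^n(5/J)^{n/3}$. For $J$ large in terms of $\rho$ this forces $|\Gamma|\geq n/4$.
\end{proof}

\section{Further remarks}\label{remarks}
\subsection{Approximation by continuous measures}
The proofs give more than almost-periods. They approximate $\mu_A$, in all the norms $\norm{\cdot}_{p\to p}$ at once, by a probability measure that is invariant under $V$, or nearly invariant in total variation under $T$. For bounded $f$, therefore, $\mu_A*f$ is close in $L^p$ to a function that is nearly constant on every translate of $T$. Theorem \ref{main} uses only the entropy of $\mu_A$, and holds for any probability measure $\mu$ with $D(\mu)\leq\log(1/\alpha)$.

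\subsection{What remains open}
We expect rank $O(d)$ to be attainable in every finite abelian group. We have not proved this for groups that have both many generators and large exponent, such as $\F_q^n$ with a constant independent of $q$. Nor have we treated non-abelian groups, or the hypothesis $|A+S|\leq K|A|$ of \cite{CS} with $S$ much smaller than $A$. Corollary \ref{L1} does not reach the polynomial Bogolyubov conjecture; indeed, by \cite[Theorem 4]{HKL}, the square of the logarithm is necessary for its total variation statement in $\F_2^n$.

\appendix
\section{Mixing for spread random variables}
Here we prove Proposition \ref{mixing}. All groups satisfy $mG=0$. Cohen and Zakharov \cite{CZ} have bootstrapped the polynomial Freiman--Ruzsa theorem to sets of moderate doubling in $\F_2^n$, and that theorem is used to deduce mixing from spreadness in \cite{LE}; our argument is in the same spirit. The comparison of sums with conditioned variables in Lemma \ref{improve} follows Gowers, Green, Manners and Tao \cite{GGMT1}.

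Write $\mathrm d[X;Y]:=H(X'-Y')-\frac12H(X)-\frac12H(Y)$, where $X',Y'$ are independent copies of $X,Y$. We use two results. The first is \cite[Theorem 1.3]{GGMT2}: for any $X,Y$ there is a subgroup $V$ whose uniform distribution is within distance $C\mathrm d[X;Y]$ of $X$. Equivalently,
\begin{equation}\label{pfr}
H(\pi_VX)+D_V(X)\leq C\,\mathrm d[X;Y].
\end{equation}
The second is the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT1}: if $Z=X+Y$ then
\begin{equation}\label{bsg}
\E_{z\sim Z}\,\mathrm d[(X\mid Z=z);(Y\mid Z=z)]\leq3I(X;Y)+2H(Z)-H(X)-H(Y).
\end{equation}

Call $h:G\to[0,\infty)$ \emph{$\kappa$-flat} if its average on every coset of every subgroup $V$ is at most $[G:V]^\kappa$. This is a variant of the spreadness of Kelley and Meka \cite{KM}. Applying \eqref{gibbs} on cosets, we see that such an $h$ satisfies
\begin{equation}\label{test}
\E\log h(X)\leq D_V(X\mid W)+\kappa\,\E\log[G:V]
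\end{equation}
whenever $W$ determines $V$. Call a pair of positive numbers $(\theta,\kappa)$ \emph{admissible} if there is a constant $M\geq0$ such that
\[ \E\log h(X+Y)\leq\theta D(X,Y)+M\,I(X;Y) \]
for every $G$, every $\kappa$-flat $h$ and all jointly distributed $X,Y$. We find one admissible pair with $\theta<1/2$ and then improve it.

\begin{lemma}\label{base}
The pair $(\theta,1/4)$ is admissible for some $\theta<1/2$.
\end{lemma}
\begin{proof}
Put $Z:=X+Y$, $\Delta:=D(X,Y)$ and $\ell:=\E\log h(Z)\leq D(Z)$. Apply \eqref{bsg} to the pair $(Z,-X)$, whose sum is $Y$. Its right side becomes $\Delta+2I(X;Y)-2D(Z)$. By \eqref{pfr} there is a subgroup $V$, determined by $Y$, with
\[ H(\pi_VZ\mid Y)+D_V(Z\mid Y)\leq C(\Delta+2I(X;Y)-2\ell). \]
Also $\E\log[G:V]\leq D(Z\mid Y)+H(\pi_VZ\mid Y)$ and $D(Z\mid Y)\leq\Delta$. Thus \eqref{test} gives $\ell\leq C(\Delta+2I(X;Y)-2\ell)+\Delta/4$, and we take $\theta=(C+\frac14)/(2C+1)$.
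\end{proof}

To make use of admissibility we decompose an arbitrary distribution into flat pieces, by means of the optimality conditions of rate--distortion theory.

\begin{lemma}\label{pieces}
For any $X$ and $\kappa>0$ there is a random coset $\mathcal C\ni X$, of a random subgroup $V$, such that the density of $X$ given $\mathcal C$ is $\kappa$-flat on $\mathcal C$ and
\[ D_V(X\mid\mathcal C)+\kappa\,\E\log[G:V]\leq D(X). \]
\end{lemma}
\begin{proof}
Let $f$ be the density of $X$ with respect to the uniform distribution. For a coset $B$ of a subgroup of index $i(B)$, put $\phi_B:=i(B)^{1-\kappa}1_B$. Choose a convex combination $\phi=\sum w_B\phi_B$ maximizing $\E\log\phi(X)$. The maximum is non-negative, since $\phi_G=1$. Differentiating gives $\E\,\phi_B(X)/\phi(X)\leq1$ for all $B$, with equality when $w_B>0$. In other words $h:=f/\phi$, taken to vanish where $f$ does, has average at most $i(B)^\kappa$ on $B$, with equality when $w_B>0$.

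Given $X$, take $\mathcal C=B$ with probability $w_B\phi_B(X)/\phi(X)$. The conditional density on $\mathcal C$ is $i(\mathcal C)^{-\kappa}h$, which is $\kappa$-flat. The left side of the claimed inequality equals $\E\log h(X)=D(X)-\E\log\phi(X)$.
\end{proof}

\begin{lemma}\label{transfer}
Let $(\theta,\kappa)$ be admissible with constant $M$, where $\theta\leq1$, and put $\iota:=I(X,U;Y,W)$. There is a random subgroup $V$ with $\E\log[G:V]\leq D(X\mid U)/\kappa$ and $I(V;Y,W)\leq\iota$ such that
\[ D(X+Y\mid U,W)\leq\theta D(X,Y\mid U,W)+E_V(Y\mid W,V)+(M+2)\iota. \]
\end{lemma}
\begin{proof}
Apply Lemma \ref{pieces} to $X$ given $U$, using fresh randomness to choose $\mathcal C$. Then $\iota=I(X,U,\mathcal C;Y,W)=\iota_1+\iota_2$, where
\[ \iota_1:=I(U,\mathcal C;Y,W),\qquad\iota_2:=I(X;Y,W\mid U,\mathcal C). \]
The first two claims follow. With $\Omega:=(U,\mathcal C,W)$ we have
\[ D(X+Y\mid U,W)\leq E_V(Y\mid\Omega)+D_V(X+Y\mid\Omega), \]
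and $E_V(Y\mid\Omega)\leq E_V(Y\mid W,V)+\iota_1$.

Now condition on $(\Omega,\pi_VY)$. Let $h$ be the density, on the appropriate coset of $V$, of the convolution of the law of $X$ given $(U,\mathcal C)$ with the conditional law of $Y$. It is $\kappa$-flat. The expected relative entropy of the conditional law of $(X,Y)$ with respect to the product of those two laws is $\iota_2$, and $I(X;Y\mid\Omega,\pi_VY)\leq\iota_2$. Admissibility in $V$ therefore gives
\[ D_V(X+Y\mid\Omega)\leq\E\log h(X+Y)+\iota_2\leq\theta D_V(X,Y\mid\Omega)+(M+1)\iota_2. \]
Finally $D_V(Y\mid\Omega)\leq D(Y\mid W)+\iota_1$ and $D_V(X\mid Y,\Omega)\leq D(X\mid U)+\iota_2$, so that $D_V(X,Y\mid\Omega)\leq D(X,Y\mid U,W)+\iota$.
\end{proof}

\begin{lemma}\label{improve}
Let $(\theta,\kappa)$ and $(\theta_1,\kappa_1)$ be admissible with constants $M$ and $M_1$, where $\theta\leq\theta_1\leq1/2$ and $\kappa\leq\kappa_1$. Suppose that $\eta:=1-4\theta_1(1-\theta)>0$. Then for $0<\epsilon<1$ the pair
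\[ \Big(\theta-\frac{\eta\theta}{2M_1+4}+C\epsilon,\ \epsilon^2\kappa\Big) \]
is admissible.
\end{lemma}
\begin{proof}
Let $h$ be $\epsilon^2\kappa$-flat, and put $\Delta:=D(X,Y)$ and $\ell:=\E\log h(X+Y)$. Since $\ell\leq\Delta$, and the new admissibility constant may be as large as we please, we may assume that $\Delta>0$ and $I(X;Y)\leq\delta\Delta$, with $\delta$ sufficiently small in terms of $\epsilon$ and $M$.

Put $(X_1,Y_1):=(X,Y)$. Let $X_2$ be a conditionally independent copy of $X_1$ given $Y_1$, and then let $Y_2$ be one of $Y_1$ given $(X_1,X_2)$. Every pair $(X_i,Y_j)$ has the law of $(X,Y)$. Write $\mathbf Z=(Z_1,\dots,Z_4):=(X_1,X_2,Y_1,Y_2)$. Its total correlation $\sum H(Z_i)-H(\mathbf Z)$ is at most $4I(X;Y)$, and $D(\mathbf Z)\leq(2+2\delta)\Delta$. Put
\[ P:=X_1-X_2,\quad Q:=Y_1-Y_2,\quad R:=X_1+Y_1,\quad R':=X_2+Y_2, \]
and $S:=P+Q=R-R'$.

\emph{Localization.} We shall construct a variable $\Omega$ that determines a subgroup $V$ and $\pi_V\mathbf Z$, starting with $\Omega$ constant and $V=G$. Let $\tau$ be the total correlation of $\mathbf Z$ given $\Omega$. Conditionally on $\Omega$, and inside $V$, apply Lemma \ref{transfer} with $(X,U,Y,W)$ equal to each of
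\begin{equation}\label{four}
(X_1,P,Y_1,Q),\quad(P,0,Q,0),\quad(X_1,0,-X_2,0),\quad(Y_1,0,-Y_2,0).
\end{equation}
In each case $\iota$ has average at most $\tau$, and we obtain a random subgroup $V'\subseteq V$. If the term $E_{V'}$ has average at most $\epsilon\Delta$ in all four cases, we stop.

Otherwise take a case in which it does not. Resample $V'$ from its conditional law given $\Omega$ and the pair $(Y,W)$ of that case. This preserves $E_{V'}$ and $\E\log[V:V']$, and ensures that $I(V';\mathbf Z\mid\Omega)\leq\tau$. Replace $\Omega$ by $(\Omega,V',\pi_{V'}\mathbf Z)$ and $V$ by $V'$. Then $\tau$ at most doubles, since conditioning on a function of each separate coordinate does not increase total correlation. Consider the two quantities
\[ \Phi_1:=D_V(\mathbf Z\mid\Omega),\qquad\Phi_2:=D_V(Y_1\mid X_1,X_2,Q,\Omega)\leq\Phi_1. \]
Each increases by at most $\tau$ on conditioning on $V'$, and then decreases by the corresponding $E_{V'}$ on passing to $V'$. This decrease exceeds $\epsilon\Delta$ for $\Phi_2$ in the first case of \eqref{four}, and for $\Phi_1$ in the other three.

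For $\delta$ small we have $(M+2)\tau\leq\epsilon\Delta/10$ and $\Phi_1\leq(2+\epsilon)\Delta$ throughout the first $13/\epsilon$ steps. So $\Phi_1+\Phi_2$ starts below $6\Delta$ and falls by at least $\epsilon\Delta/2$ at each step. The process stops within $12/\epsilon$ steps, with $\E\log[G:V]\leq36\Delta/\epsilon\kappa$.

\emph{Five inequalities.} From now on everything is conditioned on the final $\Omega$, and $\lesssim$ denotes inequality up to an additive $O(\epsilon\Delta)$. Put
\[ a:=D_V(P,Q),\quad b:=D_V(R,R'),\quad s:=D_V(S),\quad J:=I(R;P\mid S). \]
We have $D_V(R\mid P,Q)=b-s+J$ and $D_V(X_1,Y_1\mid P,Q)=\Phi_1-a$. Thus the first case of \eqref{four}, the second, and the last two together give respectively
\begin{equation}\label{three}
b-s+J\lesssim\theta(2\Delta-a),\qquad s\lesssim\theta a,\qquad a\lesssim2\theta\Delta.
\end{equation}
Next, $\epsilon^2\kappa\,\E\log[G:V]=O(\epsilon\Delta)$, so \eqref{test} applied to $R$ and $R'$ gives
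\begin{equation}\label{fourth}
2\ell\lesssim b.
\end{equation}
Finally $R-P=X_2+Y_1$ has the law of $X+Y$, and $[G:V]^{-\epsilon^2\kappa}h$ is $\kappa_1$-flat on every coset of $V$. Applying the admissibility of $(\theta_1,\kappa_1)$ to $(R,-P)$ given $S$, we get
\begin{equation}\label{fifth}
\ell\lesssim\theta_1(a+b-2s+J)+M_1J.
\end{equation}

Put $\sigma:=\theta\Delta-\ell$. By \eqref{three} and \eqref{fourth},
\[ J+(\theta a-s)\lesssim2\theta\Delta-b\lesssim2\sigma, \]
where $J\geq0$ and $s\lesssim\theta a$. Hence $J\lesssim2\sigma$, $b\lesssim2\theta\Delta$ and
\[ a-2s\lesssim(1-2\theta)a+4\sigma\lesssim2\theta(1-2\theta)\Delta+4\sigma. \]
Substituting in \eqref{fifth} gives
\[ \eta\theta\Delta\leq(1+6\theta_1+2M_1)\sigma+O((M_1+1)\epsilon\Delta). \]
Thus $\sigma\geq\eta\theta\Delta/(2M_1+4)-C\epsilon\Delta$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mixing}]
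Let $\theta_*$ be the infimum of $\theta$ over admissible pairs, so that $\theta_*<1/2$ by Lemma \ref{base}. Suppose that $\theta_*>0$. Since $4\theta_*(1-\theta_*)<1$, we may fix an admissible pair with $\theta_*<\theta_1\leq1/2$ and $4\theta_1(1-\theta_*)<1$. Admissibility is preserved on decreasing $\kappa$, so Lemma \ref{improve}, with $\theta$ close to $\theta_*$ and $\epsilon$ small, gives a contradiction. Hence $\theta_*=0$.

Now fix an admissible pair with $\theta_1=1/8$, so that $\eta\geq1/2$. With $\epsilon$ a small multiple of $\theta$, Lemma \ref{improve} takes $(\theta,\kappa)$ to $((1-c)\theta,c\theta^2\kappa)$. So $(e^{-cj},e^{-Cj^2})$ is admissible for every integer $j\geq1$.

Apply Lemma \ref{transfer} with this pair. Here $\iota=0$, so $V$ is independent of $(Y,W)$, and spreadness gives $E_V(Y\mid W,V)\leq\lambda e^{Cj^2}D(X\mid U)$. The proposition thus holds with the factor $e^{-cj}+\lambda e^{Cj^2}$. For small $\lambda$ we take $j$ to be a small multiple of $\sqrt{\log(1/\lambda)}$; for other $\lambda$ the trivial factor $1$ suffices.
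\end{proof}

\end{document}
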